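\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}

\title[Inertial manifolds without spectral gap]{On inertial manifolds
without spectral gap:\\ Pullback construction for gradient
reaction-diffusion systems in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
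\keywords{Inertial manifolds, backward-forward systems, pullback limits,
Dirichlet quotients, {\L}ojasiewicz inequality, cell-like maps.}
\subjclass[2020]{35B42, 35B41, 35K57, 37L25, 57N60}

\begin{document}

\begin{abstract}
In space dimension $d\ge2$, the known constructions of inertial manifolds
for reaction-diffusion equations require special properties of the
spectrum of the Laplacian. This article deals with dissipative gradient
systems on an \emph{arbitrary} bounded domain, in \emph{any} dimension.
The nonlinearity is assumed either to be real analytic or to have only
hyperbolic stationary states. The Allen--Cahn equation is thus covered
for all values of its parameters.

For each $\alpha>0$, a positively invariant topological manifold is
constructed that contains the global attractor and tracks every solution
at the rate $e^{-\alpha t}$. It is a closed ball of dimension
$O(\alpha^{d/2})$, and it is of class $C^1$ away from the attractor. It
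lies in a Lipschitz graph over finitely many eigenmodes, and its dynamics
is governed by a Lipschitz system of ordinary differential equations. In
particular, the attractor admits a Lipschitz Ma\~n\'e projection.

The manifold is the pullback limit of a family of backward-forward
problems. The spectral gap condition is replaced by the finite length of
the orbits, which allows Dirichlet quotients to increase by a bounded
amount only. At the points of the attractor, the charts are shown to be
continuous; they are not claimed to be Lipschitz.
\end{abstract}

\maketitle
\tableofcontents

\section{General Introduction}

An inertial manifold of a dissipative evolution equation is a
finite-dimensional, positively invariant manifold that attracts all
solutions exponentially \cite{FST,CFNT}. It provides an exact
parameterization of the small scales by the large ones, and thereby a
reduction to ordinary differential equations (ODEs). For a
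reaction-diffusion equation
\begin{equation}\label{eq:intro}
\partial_tu=\Delta u+f(x,u),\qquad x\in\Omega\subset\R^d,
\end{equation}
the classical theory requires a gap $\lambda_{N+1}-\lambda_N$ in the
spectrum of $-\Delta$ that is large compared with the Lipschitz constant
of $f$. Such gaps exist when $d=1$, where much more is known; see
\cite{Bru} and the recent work \cite{Kuk26}. Whether they exist for a
general planar domain is unknown, and they do not exist for a cube when
$d\ge3$.

Mallet-Paret and Sell \cite{MPS} went beyond the gap condition by means
of spatial averaging. Their method applies to scalar equations on
rectangles and on the three-dimensional cube, and to a few other domains
with explicit eigenfunctions \cite{Kwean}. On the four-dimensional cube,
there is a scalar equation with no normally hyperbolic inertial manifold
\cite{MPSS}. A weaker question, studied by Romanov \cite{Rom}, is whether
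the dynamics \emph{on the attractor} is that of a Lipschitz system of
ODEs. For abstract parabolic equations with bounded gaps, even this can
fail \cite{EKZ}. We refer to \cite{Zel} for a survey of these problems.
To the best of our knowledge, both questions have remained open for
\eqref{eq:intro} in a general domain with $d\ge2$, already for
$f(u)=\lambda u-u^3$.

Several substitutes are available. Exponential attractors \cite{EFNT} and
the generalized inertial manifolds of \cite{DT} need no gap, but they are
not shown to be manifolds. When the stationary states are hyperbolic, the
attractor is a finite union of unstable manifolds, and solutions are
approximated by finite-dimensional trajectories with jumps \cite{BV}. In
\cite{KS}, a gap is created by modifying the linear part of the equation.

The starting point of this article is an idea of Chekroun, Liu and Wang
\cite{CLW}. They prescribe the low modes at the present time, set the
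high modes to zero in the remote past, and take the \emph{pullback limit}
of the resulting \emph{backward-forward system}. They observe that this
limit may exist without any spectral gap. Their systems are only
partially coupled, so that the \emph{parameterizing manifolds} obtained
in this way are in general not invariant. We keep the full coupling, as
is done under a gap condition in \cite{DPD}, and we show that for
gradient systems the pullback limit still exists and is an invariant
manifold.

More precisely, let $f$ be a dissipative gradient that is real analytic
in $u$, or that has only hyperbolic stationary states. For any bounded
domain in any dimension, we prove the following.
\begin{itemize}
\item[(1)] The attractor is a Lipschitz graph over finitely many
eigenmodes, and its dynamics is governed by a Lipschitz system of ODEs
(Theorem~\ref{thm:attractor}).
\item[(2)] For each $\alpha>0$, the attractor lies in the interior of a
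positively invariant topological ball of finite dimension, which has the
same two properties and tracks every solution at the rate
$e^{-\alpha t}$ (Theorem~\ref{thm:main}).
\end{itemize}
Statement (1) answers Romanov's question for this class of equations.
Statement (2) solves the existence problem for inertial manifolds, for
the same class, in the topological category. The definition in \cite{FST}
also asks for Lipschitz charts. We obtain them only away from the
attractor; see Remark~\ref{rem:scope}.

The proof has three ingredients. First, the orbits have uniformly bounded
length, by the {\L}ojasiewicz--Simon inequality \cite{Loj,Sim,Kur}. The
difference of two solutions therefore solves a self-adjoint equation
whose potential has bounded variation in time, and its Dirichlet quotient
can increase only by a universal constant. Second, this bound makes a
backward-forward problem solvable as soon as the two sets of prescribed
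modes are separated by a wide band of free modes. Third, the pullback
limit is a uniform limit of embeddings of $\R^N$, and it is recognized as
a manifold by Edwards' cell-like approximation theorem \cite{Edw}.

The differential inequalities for Dirichlet quotients are classical
\cite{AN,BT,Ghi}. They were applied to attractors in \cite{Kuk07}, and to
solutions with exponential backward growth in \cite{CFKM}. Generating an
invariant set from a large sphere of low modes goes back to \cite{CFNT}.
What seems to be new is the use of finite length in place of a gap,
together with the second and third ingredients.

The article is organized as follows. Section~\ref{s:prelim} introduces
the framework. Section~\ref{s:quot} contains the bound on Dirichlet
quotients and the proof of (1). The pullback limit is constructed in
Section~\ref{s:pullback}, and (2) is proved in Section~\ref{s:main}.
Appendix~\ref{app} proves the {\L}ojasiewicz--Simon inequality in the form
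that we need.

\section{Preliminaries}\label{s:prelim}

\subsection{Gradient reaction-diffusion systems}
Let $\Omega\subset\R^d$ be a bounded open set, and let
$H=L^2(\Omega;\R^m)$, with norm $\|\cdot\|$. The norm of $L^\infty$ is
denoted by $\|\cdot\|_\infty$. We consider the system
\begin{equation}\label{RD}
u'+Au=f(x,u).
\end{equation}
The letter $C$ stands for constants that depend only on $A$ and $f$.

\medskip\noindent
{\bf Assumptions about the operator $A$.}
Either $A=-\Delta$ with Dirichlet conditions, or $\Omega$ is a Lipschitz
domain and $A=I-\Delta$ with Neumann conditions. In both cases $A$ acts
componentwise, and $e^{-tA}$ preserves positivity, is a contraction on
$L^\infty$, and satisfies \cite{Dav}
\begin{equation}\label{ultra}
\|e^{-tA}\|_{L^2\to L^\infty}\le Ct^{-d/4},\qquad t>0.
\end{equation}
Let $0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $A$, and let
$\fn(\lambda)=\#\{j:\lambda_j\le\lambda\}$. By \eqref{ultra}, the squared
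Hilbert--Schmidt norm of $e^{-A/\lambda}$ is at most $C\lambda^{d/2}$, so
$\fn(\lambda)\le C\lambda^{d/2}$. We denote by $P_k$ the orthogonal
projector onto the first $k$ eigenfunctions, and we set $Q_k=I-P_k$.

\medskip\noindent
{\bf Assumptions about the nonlinearity $f$.}
\begin{itemize}
\item[(H1)] $f=\nabla_sG$, where $G(x,s)$ is measurable in $x\in\Omega$
and $C^3$ in $s\in\R^m$. The function $G$ and its $s$-derivatives up to
order three are bounded on $\Omega\times\{|s|\le r\}$ for each $r$.
\item[(H2)] There is $R_0>0$ such that $f(x,s)\cdot s\le0$ for
$|s|\ge R_0$.
\item[(H3)] One of the following holds, where $R=R_0+1$.
\begin{itemize}
\item[(a)] The functions $G(x,\cdot)$ extend holomorphically to a fixed
complex neighborhood of $\{|s|\le R\}$, with a bound independent of $x$.
\item[(b)] For each bounded stationary solution $e$, the operator
$A-f_s(\cdot,e)$ is injective.
\end{itemize}
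\end{itemize}
Case (a) includes $f(u)=\lambda u-|u|^2u$ for all $\lambda\in\R$ and all
$m\ge1$. Case (b) is known to be generic for scalar equations in smooth
domains \cite{BV,BP}.

By Kato's inequality and (H2), the function $(|u|-R_0)_+$ is a
subsolution of the linear equation. Thus
\begin{equation}\label{maxp}
(|u(t)|-R_0)_+\le e^{-tA}(|u(0)|-R_0)_+ .
\end{equation}
Solutions with bounded data are therefore global, and the set
\[
\cB=\{u:\|u\|_\infty\le R\}
\]
is positively invariant and absorbing. The global attractor $\cA$ is the
set of values of the bounded solutions that are defined on all of $\R$.
Such solutions satisfy $\|u(t)\|_\infty\le R_0$.

\subsection{The prepared equation}
Let $\zeta:[0,\infty)\to[0,1]$ be smooth, compactly supported, and equal
to $1$ on $[0,R]$. Set $\tilde f(x,s)=\zeta(|s|)f(x,s)$. By (H2), there is
$C_0$ such that $\langle\tilde f(\cdot,u),u\rangle\le C_0$ for all
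$u\in H$. We fix $\rho$ with $\rho^2\ge R^2|\Omega|$ and
$\lambda_1\rho^2\ge2C_0$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, with
$\chi=1$ on $[0,\rho]$ and $\chi=0$ on $[2\rho,\infty)$. The prepared
equation is
\begin{equation}\label{PE}
u'+Au=F(u),\qquad F(u):=\chi(\|u\|)\,\tilde f(\cdot,u).
\end{equation}
It coincides with \eqref{RD} on $\cB$, and it is linear where
$\|u\|\ge2\rho$. We fix $L\ge1$ that bounds $\sup\|F\|$, the Lipschitz
constant of $F:H\to H$, and $|f_s|$ on $\Omega\times\{|s|\le R\}$.

Let $S(t)$ be the semiflow of \eqref{PE} on $H$, and let $B_r$ be the
closed ball of radius $r$ centered at $0$ in $H$. We use the following
standard facts; see \cite{Hen} for the general theory.
\begin{itemize}
\item[(P1)] If $\|u\|\ge\rho$, then
$\frac{\dd}{\dd t}\|u\|^2\le-\lambda_1\|u\|^2$. Hence $B_r$ is positively
invariant for each $r\ge\rho$.
\item[(P2)] Estimate \eqref{maxp} holds for \eqref{PE}. Hence
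$S(t)B_r\subset\cB$ for $t$ large, depending on $r$. The solutions of
\eqref{PE} that are bounded in $H$ on all of $\R$ are exactly those on
$\cA$.
\item[(P3)] The map $S(t)$ is $e^{Lt}$-Lipschitz. Solutions are classical
for $t>0$. Those that start in a bounded set are bounded in $D(A^{1/2})$,
and equicontinuous in $H$, on compact subintervals of $(0,\infty)$.
\item[(P4)] The map $F$ is G\^ateaux differentiable, and
$(u,\xi)\mapsto DF(u)\xi$ is continuous by dominated convergence. By
Gronwall's lemma, $S(t)$ is G\^ateaux differentiable and
$(t,u,\xi)\mapsto DS(t)(u)\xi$ is continuous. Since $S(t)$ is Lipschitz,
the chain rule holds along $C^1$ curves.
\end{itemize}

\subsection{Finite length of the orbits}
If $u$ and $v$ are solutions in $\cB$, then $w=u-v$ satisfies
\begin{equation}\label{V}
w'+Aw=V(t)w,\qquad
V(t,x)=\int_0^1f_s\bigl(x,v+\sigma(u-v)\bigr)\,\dd\sigma .
\end{equation}
The matrix $V$ is symmetric by (H1), and $|V|\le L$. Iterating Duhamel's
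formula gives $|w(t+1)|\le e^Le^{-A}|w(t)|$. Hence, by \eqref{ultra},
\begin{equation}\label{smooth}
\|w(t+1)\|_\infty\le C\|w(t)\| .
\end{equation}

\begin{lem}\label{lem:length}
For each solution $u$ with $u(0)\in\cB$, there is a function
$\beta_u\ge0$ such that
\[
\int_2^\infty\beta_u\le C\qquad\text{and}\qquad
\|u(t)-u(s)\|_\infty\le\int_s^t\beta_u\quad(2\le s\le t).
\]
\end{lem}

\begin{proof}
Set $\cE(u)=\frac12\|A^{1/2}u\|^2-\int_\Omega G(x,u)\,\dd x$ and
$\cE'(u)=Au-f(\cdot,u)$. Then $u'=-\cE'(u)$ and
$\frac{\dd}{\dd t}\cE(u)=-\|u'\|^2$. By (P3), there are constants $E_\pm$,
independent of $u$, such that $E_-\le\cE(u(t))\le E_+$ for $t\ge1$.
Appendix~\ref{app} provides a finite set $\mathcal C\subset\R$ and
$\theta\in(0,\frac12]$ such that
\begin{equation}\label{LS}
\dist(\cE(u),\mathcal C)^{1-\theta}\le C\|\cE'(u)\|
\quad\text{if }u\in\cB\cap D(A)\text{ and }\cE(u)\le E_+ .
\end{equation}
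Wherever $u'\ne0$, we therefore have
$\|u'\|\le-C\dist(\cE(u),\mathcal C)^{\theta-1}\frac{\dd}{\dd t}\cE(u)$.
Consequently
\[
\int_1^\infty\|u'\|\,\dd t\le
C\int_{E_-}^{E_+}\dist(r,\mathcal C)^{\theta-1}\,\dd r<\infty .
\]
By \eqref{smooth}, applied to two time translates of $u$, we may take
$\beta_u(t)=C\|u'(t-1)\|$.
\end{proof}

\section{Dirichlet Quotients and Parameterization of the Attractor}
\label{s:quot}

For $w\ne0$, we set $\Lambda(w)=\|A^{1/2}w\|^2/\|w\|^2$, with the value
$+\infty$ if $w\notin D(A^{1/2})$. We first recall two classical
computations.

\begin{lem}\label{lem:quot}
Let $w'+Aw=g$ on $[s,t]$, with $0\ne w(s)\in D(A^{1/2})$. In each of the
following cases, $w$ does not vanish on $[s,t]$.
\begin{itemize}
\item[(i)] If $\|g\|\le b\|w\|$ for a function $b\le L$, then
$\Lambda(w(t))\le\Lambda(w(s))+\frac12\int_s^tb^2$.
\item[(ii)] Let $g=Vw$, where the operators $V(r)$ are self-adjoint,
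$\|V(r)\|\le L$, and $\|V(r')-V(r)\|\le\int_r^{r'}\beta$ for $r\le r'$.
Then $\Lambda(w(t))\le\Lambda(w(s))+2L+\int_s^t\beta$.
\end{itemize}
\end{lem}

\begin{proof}
By maximal regularity, $w\in H^1(s,t;H)\cap L^2(s,t;D(A))$. This justifies
the computations below, as long as $w\ne0$. In case (i),
\[
\frac{\dd\Lambda}{\dd t}
=\frac{-2\|(A-\Lambda)w\|^2+2\langle g,(A-\Lambda)w\rangle}{\|w\|^2}
\le\frac{b^2}{2}.
\]
In case (ii), set $\Lambda_V=\langle(A-V)w,w\rangle/\|w\|^2$. Since $A-V$
is self-adjoint,
\[
\frac{\dd\Lambda_V}{\dd t}\le
-2\,\frac{\|(A-V-\Lambda_V)w\|^2}{\|w\|^2}+\beta\le\beta ,
\]
and $|\Lambda-\Lambda_V|\le L$. In both cases $\Lambda$ stays bounded. As
$\frac{\dd}{\dd t}\log\|w\|\ge-\Lambda-L$, the function $w$ cannot vanish.
\end{proof}

The next proposition takes the place of the spectral gap condition in all
that follows.

\begin{prop}\label{prop:mono}
There is a constant $\kappa\ge\max\{L,\lambda_6\}$ with the following
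property. Let $u,v$ be solutions of \eqref{PE} on an interval
$[t_0,t_1]$, and let $w$ be one of the following functions:
\begin{itemize}
\item[(a)] the difference $u-v$;
\item[(b)] a solution of $w'+Aw=DF(u)w$;
\item[(c)] $w(t)=z(t_0+t_1-t)$, where $-z'+Az=DF(u)^*z$.
\end{itemize}
If $w(t_0)\ne0$, then $w$ never vanishes,
\begin{equation}\label{mono}
\boxed{\Lambda(w(t))\le\Lambda(w(s))+\kappa,\qquad t_0\le s\le t\le t_1,}
\end{equation}
and, almost everywhere,
\begin{equation}\label{rate}
\Bigl|\frac{\dd}{\dd t}\log\|w\|+\Lambda(w)\Bigr|\le\kappa .
\end{equation}
In particular, $S(t)$, $DS(t)(u)$ and $DS(t)(u)^*$ are injective.
\end{prop}

\begin{proof}
In all cases $w'+Aw=g$ with $\|g\|\le L\|w\|$. This gives \eqref{rate}.
Moreover $w(t)\in D(A^{1/2})$ for $t>t_0$, so $w$ never vanishes by
Lemma~\ref{lem:quot}(i).

Extend $u$ to $[t_0,\infty)$, and let $a(u)$ be the first time $t\ge t_0$
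at which $u(t)\in B_{2\rho}$. By (P2), there is a constant $\tau$ such
that $u(t)\in\cB$ for $t\ge a(u)+\tau-2$.

Consider case (a). We may assume that $a:=a(u)\ge a(v)$. For
$t\ge a+\tau$, equation \eqref{V} holds. By (H1) and
Lemma~\ref{lem:length}, Lemma~\ref{lem:quot}(ii) applies there, with
$\beta\ge0$ of integral at most $C$. For $t\le a+\tau$, we apply
Lemma~\ref{lem:quot}(i), with $b$ chosen as follows.
\begin{itemize}
\item If $t<a(v)$, then $g=0$, and we take $b=0$.
\item If $a(v)\le t<a$, then $F(u)=0$ and $\|v\|\le2\rho$. Since $u$
solves the linear equation on $[t,a]$, we have
$\|u(t)\|\ge2\rho e^{\lambda_1(a-t)}$. We take
\[
b(t)=\min\Bigl\{L,\ \frac{L}{2\rho\,(e^{\lambda_1(a-t)}-1)}\Bigr\}.
\]
\item If $a\le t\le a+\tau$, we take $b=L$.
\end{itemize}
Then $\int b^2\le C$, and \eqref{mono} follows.

In case (b), $DF(u(t))=0$ for $t<a(u)$. For $t\ge a(u)+\tau$, this
operator is the multiplication by $f_s(\cdot,u(t))$, which is
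self-adjoint and has total variation at most $C$. In between, its norm is
at most $L$. So Lemma~\ref{lem:quot} applies as before. In case (c), the
same three intervals occur in the reverse order.
\end{proof}

\begin{cor}\label{cor:cone}
Let $\gamma\ge0$, and let $u,v$ be solutions of \eqref{PE} on
$(-\infty,0]$ that are $O(e^{\gamma|t|})$ in $H$. Set $w=u-v$. Then
\[
\|A^{1/2}w(0)\|^2\le(\gamma+2\kappa)\|w(0)\|^2 .
\]
If $\lambda_{k+1}\ge2(\gamma+2\kappa)$, then
$\|Q_kw(0)\|\le\|P_kw(0)\|$.
\end{cor}

\begin{proof}
Suppose that $w(0)\neq0$ and $\Lambda(w(0))\ge\gamma+2\kappa+\varepsilon$
for some $\varepsilon>0$. By \eqref{mono},
$\Lambda(w(t))\ge\gamma+\kappa+\varepsilon$ for all $t\le0$. By
\eqref{rate}, $\|w(t)\|\ge e^{(\gamma+\varepsilon)|t|}\|w(0)\|$, a
contradiction. The second assertion follows from
$\lambda_{k+1}\|Q_kw\|^2\le\|A^{1/2}w\|^2$.
\end{proof}

\begin{thm}\label{thm:attractor}
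Assume {\rm(H1)--(H3)}, and let $k=\fn(4\kappa)$. There is a
$1$-Lipschitz map $h_0:P_kH\to Q_kH$ whose graph contains $\cA$. For each
solution $u$ on $\cA$, the function $p=P_ku$ solves the globally
Lipschitz system
\[
p'+Ap=P_k\tilde f\bigl(\cdot,p+h_0(p)\bigr).
\]
Moreover, for all $u,v\in\cA$ and $t\ge0$,
\[
\|u-v\|_\infty\le C\|P_k(u-v)\|,\qquad
\|S(t)u-S(t)v\|\ge e^{-3\kappa t}\|u-v\| .
\]
\end{thm}

\begin{proof}
By Corollary~\ref{cor:cone} with $\gamma=0$, the map $P_ku\mapsto Q_ku$ is
well defined and $1$-Lipschitz on $P_k\cA$. We extend it by Kirszbraun's
theorem. Differences of solutions on $\cA$ satisfy $\Lambda\le2\kappa$ at
all times, so the last inequality follows from \eqref{rate}. Applying it
on $[-1,0]$ and using \eqref{smooth}, we get the $L^\infty$ estimate.
\end{proof}

\section{Backward-Forward Problems and their Pullback Limit}
\label{s:pullback}

From now on we fix $\alpha>0$, and we set
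\begin{equation}\label{dims}
\mu=\alpha+3\kappa,\qquad n=\fn(\alpha+2\kappa),\qquad
N=\fn(13\mu),\qquad D=\fn(28\mu).
\end{equation}
Then $6\le n\le N\le D\le C(1+\alpha)^{d/2}$.

\subsection{The backward-forward problem}
For $T\ge0$ and $\xi\in P_NH$, consider the problem
\begin{equation}\label{BF}
\boxed{v'+Av=F(v)\ \text{ on }[-T,0],\qquad P_Nv(0)=\xi,\qquad
Q_Nv(-T)=0.}
\end{equation}
Without a spectral gap, its solution need not be unique. We therefore
work with the set of all the values $v(0)$, as $\xi$ varies. This set is
\[
\fM_T:=S(T)P_NH .
\]
The candidate for the limit of $\fM_T$ is defined as follows.

\begin{defi}
A solution $v$ of \eqref{PE} is \emph{admissible} if $v(t)\in P_NH$
whenever $\|v(t)\|>2\rho$. We denote by $\fM$ the set of values of the
admissible solutions that are defined on all of $\R$.
\end{defi}

Since \eqref{PE} is linear outside the positively invariant ball
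$B_{2\rho}$, every solution that starts in $P_NH$ is admissible.

\begin{lem}\label{lem:M}
\begin{itemize}
\item[(i)] Let $v_j$ be admissible on $[-T_j,\infty)$, with
$T_j\to\infty$ and $v_j(0)$ bounded. Then a subsequence converges locally
uniformly to an admissible solution on $\R$.
\item[(ii)] The set $\fM$ is closed, its bounded subsets are precompact,
and $S(t)\fM=\fM$. It coincides with $P_NH$ outside $B_{2\rho}$. It
contains $\cA$, and
\[
\fM\setminus\cA=\{S(t)p:\ t\ge0,\ p\in P_NH,\ \|p\|>2\rho\}.
\]
\item[(iii)] The set $\fM$ lies in the graph of a $1$-Lipschitz map
$h:P_DH\to Q_DH$.
\end{itemize}
\end{lem}

\begin{proof}
Until it reaches $B_{2\rho}$, an admissible solution solves the linear
equation in $P_NH$. Hence
\begin{equation}\label{growth}
\|v(t)\|\le e^{\lambda_N|t|}\max\{2\rho,\|v(0)\|\},\qquad t\le0 .
\end{equation}
Assertion (i) follows from (P1), (P3) and the Arzel\`a--Ascoli theorem,
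since admissibility passes to the limit. The topological assertions of
(ii) follow from (i), and the invariance is clear. A point
$p\in P_NH\setminus B_{2\rho}$ belongs to $\fM$, because it can be
continued backward by the linear flow. An admissible solution on $\R$
either stays in $B_{2\rho}$, and then lies on $\cA$, or passes through
such a point $p$. In the latter case it never meets $\cA$, as $S(t)$ is
injective. This proves (ii).

Finally, $\lambda_N+2\kappa\le14\mu$ and $\lambda_{D+1}>28\mu$. So (iii)
follows from \eqref{growth}, Corollary~\ref{cor:cone} with
$\gamma=\lambda_N$, and Kirszbraun's theorem.
\end{proof}

\subsection{Corrections along $\fM_T$}
The next lemma solves a linear backward-forward problem. The modes beyond
$N$ are prescribed in the past, the first $n$ modes are prescribed in the
future, and the band between $n$ and $N$ is left free.

\begin{lem}\label{lem:lin}
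Let $T\ge0$, and let $T'=0$ or $T'\ge1$. Let $p\in P_NH$ and
$x,\xi\in H$. Then there is $e\in\mathcal T:=DS(T')(p)P_NH$ such that
\begin{gather*}
\|e\|\le2\|\xi\|,\qquad P_nDS(T)(x)(\xi+e)=0,\\
\|DS(t)(x)(\xi+e)\|\le3e^{-\alpha t}\|\xi\|\quad(0\le t\le T).
\end{gather*}
\end{lem}

\begin{proof}
Let $Z=DS(T)(x)^*P_nH$. Since $\lambda_n\le\alpha+2\kappa$,
Proposition~\ref{prop:mono}(c) gives $\Lambda(z)\le\mu$ for all
$z\in Z\setminus\{0\}$. Let $\Pi$ be the orthogonal projector onto
$\mathcal T$.

\medskip\noindent
{\bf Step 1. Transversality.} We claim that
\begin{equation}\label{angle}
\|\Pi z\|\ge\tfrac12\|z\|,\qquad z\in Z .
\end{equation}
If $T'=0$, then $\Pi=P_N$, and $\|Q_Nz\|^2\le\|z\|^2/13$ gives the claim.

Let $T'\ge1$, and let $0\ne y\perp\mathcal T$. Let $w$ be the function in
Proposition~\ref{prop:mono}(c) that is associated with the orbit of $p$ on
$[0,T']$ and satisfies $w(0)=y$. Then $w(T')=DS(T')(p)^*y$ is orthogonal
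to $P_NH$, so $\Lambda(w(T'))>13\mu$. By \eqref{mono} and \eqref{rate},
\[
\|w(t)\|\le e^{-(13\mu-2\kappa)t}\|y\|\le e^{-12\mu t}\|y\|,
\qquad0\le t\le T' .
\]
Take $\sigma=1/(8\mu)\le1$. Duhamel's formula gives
\[
\|e^{-\sigma A}y\|\le(e^{-3/2}+L\sigma)\|y\|\le\tfrac38\|y\| .
\]
On the other hand, by Jensen's inequality and the spectral theorem,
$\|e^{-\sigma A}z\|\ge e^{-\sigma\mu}\|z\|\ge\frac78\|z\|$ for $z\in Z$.
Writing $z=\Pi z+y$, we obtain
$\frac78\|z\|\le\|\Pi z\|+\frac38\|z\|$, which is \eqref{angle}.

\medskip\noindent
{\bf Step 2. Choice of $e$.} By \eqref{angle}, the linear functional
$\Pi z\mapsto-\langle\xi,z\rangle$ is well defined on $\Pi Z$ and has norm
at most $2\|\xi\|$. Let $e\in\Pi Z$ represent it. Then $\xi+e\perp Z$,
that is, $P_nDS(T)(x)(\xi+e)=0$.

Set $w(t)=DS(t)(x)(\xi+e)$. If $w\not\equiv0$, then
$\Lambda(w(T))\ge\lambda_{n+1}>\alpha+2\kappa$. By \eqref{mono} and
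\eqref{rate}, $\|w(t)\|\le e^{-\alpha t}\|\xi+e\|$ on $[0,T]$.
\end{proof}

We shall twice use the following consequence of locally Lipschitz
partitions of unity.

\medskip\noindent
{\bf Selection principle.} {\it Let $Y$ be a metric space. For each
$y\in Y$, let $K(y)$ be a nonempty convex subset of $P_NH$. Assume that
$\{y:X\in K(y)\}$ is open for each $X\in P_NH$. Then there is a locally
Lipschitz map $X:Y\to P_NH$ with $X(y)\in K(y)$ for all $y$.}

\begin{lem}\label{lem:corr}
Let $T\ge0$, $T'\ge1$ and $\gamma>0$. There is a continuous map
$\Theta:P_NH\times H\to P_NH$ with the following properties. Given
$(p,x)$, set $v=S(T')p$ and $\hat v=S(T')\Theta(p,x)$. Then
$\Theta(p,v)=p$, and
\begin{align}
\|\hat v-v\|&\le3\|x-v\|,\label{c1}\\
\|S(t)\hat v-S(t)x\|&\le4e^{-\alpha t}\|x-v\|
\qquad(0\le t\le T),\label{c2}\\
\|P_n(S(T)\hat v-S(T)x)\|&\le\gamma\|x-v\| .\label{c3}
\end{align}
\end{lem}

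\begin{proof}
For $q\in P_NH$, $s\in[0,1]$ and $\xi\in H\setminus\{0\}$, set
$y=S(T')q+s\xi$. Let $K(q,s,\xi)$ be the set of all $X\in P_NH$ for which
$e=DS(T')(q)X$ satisfies
\begin{gather*}
\|e\|<3\|\xi\|,\qquad
\max_{0\le t\le T}e^{\alpha t}\|DS(t)(y)(\xi+e)\|<4\|\xi\|,\\
\|P_nDS(T)(y)(\xi+e)\|<\gamma\|\xi\| .
\end{gather*}
This set is convex, and it is nonempty by Lemma~\ref{lem:lin}. The
openness condition holds by (P4). Let $X(q,s,\xi)$ be a locally Lipschitz
selection. By Proposition~\ref{prop:mono}(b),
$\|e\|\ge e^{-(\lambda_N+2\kappa)T'}\|X\|$, so that
\begin{equation}\label{Xbound}
\|X(q,s,\xi)\|\le3e^{(\lambda_N+2\kappa)T'}\|\xi\| .
\end{equation}

Let $\xi=x-v$. If $\xi=0$, set $\Theta(p,x)=p$. Otherwise, solve
$\dd q/\dd s=X(q,s,\xi)$ on $[0,1]$ with $q(1)=p$, and set
$\Theta(p,x)=q(0)$. By \eqref{Xbound}, this solution exists and $\Theta$
is continuous, also where $\xi=0$.

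The curve $S(T')q(s)$ joins $\hat v$ to $v$ and has derivative $e$. The
curve $y(s)=S(T')q(s)+s\xi$ joins $\hat v$ to $x$ and has derivative
$\xi+e$. Integrating the three inequalities above over $s\in[0,1]$ gives
\eqref{c1}--\eqref{c3}.
\end{proof}

\subsection{Asymptotic completeness and the pullback limit}

\begin{prop}\label{prop:track}
For each $x\in B_\rho$, there is $v\in\fM\cap B_{7\rho}$ such that
\[
\|S(t)x-S(t)v\|\le8\rho e^{-\alpha t},\qquad t\ge0 .
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:corr} with $T'=T\ge1$ and $p=0$. Since
$S(T)0\in B_\rho$, we obtain $\hat v_T\in\fM_T\cap B_{7\rho}$ with
\begin{equation}\label{finiteT}
\|S(t)\hat v_T-S(t)x\|\le8\rho e^{-\alpha t},\qquad0\le t\le T .
\end{equation}
We let $T\to\infty$ and use Lemma~\ref{lem:M}(i).
\end{proof}

\begin{prop}\label{prop:psi}
There are homeomorphisms $\eta_T$ of $P_NH$, $T\ge0$, and a proper
continuous surjection $\psi:P_NH\to\fM$, such that the maps
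$\psi_T:=S(T)\circ\eta_T$ satisfy
\begin{equation}\label{PB}
\boxed{\sup_{p\in P_NH}\|\psi_T(p)-\psi(p)\|\le
\varepsilon_T:=\frac{4L}{\alpha}\,e^{-\alpha T}.}
\end{equation}
If $a\in\fM\setminus\cA$, then $\psi^{-1}(a)$ is a single point. If
$\psi(p)\in\cA$, then $\|\eta_T(p)\|<3\rho$ for all $T$.
\end{prop}

In particular, $\fM_T$ converges to $\fM$ exponentially fast in the
Hausdorff distance.

\begin{proof}
{\bf Step 1. Construction of $\eta_T$ and $\psi$.}
It is convenient to work first with a linear estimate. For $T\ge0$ and
$q\in P_NH$ with $\|q\|<3\rho$, let $K(T,q)$ be the set of all
$\delta\in P_NH$ such that
\begin{equation}\label{delta}
\|\delta\|<3L,\qquad\|DS(T)(q)(Q_NF(q)+\delta)\|<4Le^{-\alpha T}.
\end{equation}
It is nonempty by Lemma~\ref{lem:lin}, applied with $T'=0$, $x=q$ and
$\xi=Q_NF(q)$. For $\|q\|\ge3\rho$, set $K(T,q)=\{0\}$. Since $\delta=0$
satisfies \eqref{delta} whenever $\|q\|\ge2\rho$, the selection principle
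applies. Let $\delta(T,q)$ be a locally Lipschitz selection.

Let $\eta_T$ be the flow, from time $0$ to time $T$, of
\[
\frac{\dd q}{\dd T}=Aq-P_NF(q)+\delta(T,q),\qquad q\in P_NH .
\]
The vector field is locally Lipschitz and has linear growth, so each
$\eta_T$ is a homeomorphism. For $q\in P_NH\subset D(A)$, the semigroup
property gives $\partial_TS(T)q=DS(T)(q)(-Aq+F(q))$. Hence, with
$q=\eta_T(p)$,
\begin{equation}\label{dpsi}
\frac{\dd}{\dd T}\psi_T(p)=DS(T)(q)\bigl(Q_NF(q)+\delta(T,q)\bigr).
\end{equation}
By \eqref{delta}, $\psi_T$ converges uniformly to a continuous map
$\psi$, and \eqref{PB} holds. Since $\psi_0$ is the identity,
$\psi(p)-p$ is bounded, and so $\psi$ is proper.

\medskip\noindent
{\bf Step 2. The range of $\psi$.}
By Lemma~\ref{lem:M}(i), $\psi(P_NH)\subset\fM$. The range is closed, as
$\psi$ is proper. By \eqref{PB}, it is thus enough to show that
$\dist(a,\fM_T)\to0$ for each $a\in\fM$.

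If $a\notin\cA$, then $a\in\fM_T$ for all large $T$. If $a\in\cA$, let
$a(\cdot)$ be the solution on $\cA$ with $a(0)=a$. Estimate
\eqref{finiteT}, with $x=a(-T)$ and $t=T$, gives
$\dist(a,\fM_{2T})\le8\rho e^{-\alpha T}$.

\medskip\noindent
{\bf Step 3. The fibers of $\psi$.}
Where $\|q\|\ge3\rho$, the vector field of Step 1 equals $Aq$ and the
right-hand side of \eqref{dpsi} vanishes. Suppose that
$\|\eta_{T_0}(p)\|\ge3\rho$ for some $T_0$. Then $\|\eta_T(p)\|\ge3\rho$
and $\psi(p)=\psi_T(p)$ for all $T\ge T_0$. In particular,
$\psi(p)\notin\cA$ by Lemma~\ref{lem:M}(ii). If instead
$\|\eta_T(p)\|<3\rho$ for all $T$, then $\psi(p)$ lies on a solution that
stays in $B_{3\rho}$ for all $t\in\R$, so that $\psi(p)\in\cA$.

Hence $\psi(p)=\psi(p')\notin\cA$ implies $\psi_T(p)=\psi_T(p')$ for large
$T$. Since $\psi_T$ is injective, $p=p'$.
\end{proof}

\begin{rem}
The map $P_N\psi$ differs from the identity by a bounded map, so
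$P_N\fM=P_NH$ by Brouwer's theorem. The low modes can thus be prescribed
arbitrarily on $\fM$, as in \eqref{BF}. They need not determine the point
of $\fM$, but the first $D$ modes do.
\end{rem}

\section{Existence of Inertial Manifolds}\label{s:main}

We can now state the main result. It concerns the original system
\eqref{RD}, with no modification.

\begin{thm}\label{thm:main}
Assume {\rm(H1)--(H3)}, and let $\alpha>0$. There are integers
$N\le D\le C(1+\alpha)^{d/2}$, a set $\cI\subset\cB$, and a $1$-Lipschitz
map $h:P_DH\to Q_DH$, with the following properties.
\begin{itemize}
\item[(i)] The set $\cI\subset H$ is homeomorphic to the closed unit ball
of $\R^N$. Its interior $\mathring\cI$, as a manifold with boundary,
contains $\cA$. The set $\mathring\cI\setminus\cA$ is a $C^1$ submanifold
of $H$.
\item[(ii)] The set $\cI$ is positively invariant under \eqref{RD}.
\item[(iii)] For each solution $u$ of \eqref{RD} with $u(0)\in L^\infty$,
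there are a time $t_0$, depending only on $\|u(0)\|_\infty$, and a
solution $v:[t_0,\infty)\to\cI$ of \eqref{RD}, such that
\[
\|u(t)-v(t)\|\le Ce^{-\alpha(t-t_0)},\qquad t\ge t_0 .
\]
\item[(iv)] The set $\cI$ lies in the graph of $h$. The solutions on
$\cI$ are exactly the functions $p+h(p)$, where $p$ starts in $P_D\cI$
and solves the globally Lipschitz system
\begin{equation}\label{IF}
\boxed{p'+Ap=P_D\tilde f\bigl(\cdot,p+h(p)\bigr).}
\end{equation}
\end{itemize}
\end{thm}

Properties (iii) and (iv) give at once the following corollary. In the
language of \cite{CLW}, the parameterization error of $h$ decays
exponentially along every solution.

\begin{cor}
With $u$ and $t_0$ as in {\rm(iii)},
\[
\|Q_Du(t)-h(P_Du(t))\|\le Ce^{-\alpha(t-t_0)},\qquad t\ge t_0 .
\]
\end{cor}

\begin{rem}\label{rem:scope}
\hspace*{1em}
\begin{itemize}
\item[1)] We do not prove that $\cI$ has Lipschitz charts at the points of
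$\cA$, nor that it is a graph over $P_NH$. Whether a Lipschitz inertial
manifold exists in this generality is left open. Normal hyperbolicity is
not claimed either; compare \cite{MPSS}.
\item[2)] Assumption (H3) is used only in Lemma~\ref{lem:length}. Smooth
nonanalytic gradients with degenerate stationary states are covered
whenever the conclusion of that lemma holds, but not in general.
\item[3)] The order of $D$ cannot be improved. If $f=0$, then by (iii) the
projection of $\cI$ onto the modes with $\lambda_j<\alpha$ has nonempty
interior. By (iv), $D$ is at least the number of these modes, which is of
order $\alpha^{d/2}$ by Weyl's law.
\end{itemize}
\end{rem}

\noindent
{\bf Results from geometric topology.}
A nonempty compact subset of $\R^N$ is \emph{cell-like} if it is
contractible in each of its neighborhoods. Let $\mathbb D$ be the closed
two-dimensional disk. A metric space $X$ has the \emph{disjoint disks
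property} if any two continuous maps $\mathbb D\to X$ can be uniformly
approximated by two continuous maps with disjoint images.

Let $\pi:\R^N\to X$ be a proper continuous surjection onto a metric
space, and assume that all its fibers are cell-like. We use the following
three theorems.
\begin{itemize}
\item[(T1)] For each continuous $g:\mathbb D\to X$ and each
$\varepsilon>0$, there is a continuous $\tilde g:\mathbb D\to\R^N$ such
that $\pi\circ\tilde g$ is $\varepsilon$-close to $g$; see \cite{Lac} and
\cite[\S16]{Daverman}.
\item[(T2)] (Edwards) If $N\ge5$, and if $X$ is finite-dimensional and has
the disjoint disks property, then $X$ is homeomorphic to $\R^N$; see
\cite{Edw} and \cite[\S24]{Daverman}.
\item[(T3)] (Brown) Let $\Sigma\subset\R^N$ be a bicollared topological
$(N-1)$-sphere. Then the closure of the bounded component of
$\R^N\setminus\Sigma$ is a closed $N$-ball \cite{Brown}.
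\end{itemize}

\medskip\noindent
{\bf Skeleton of the proof of Theorem~\ref{thm:main}.}
The map $\psi$ of Proposition~\ref{prop:psi} may fail to be injective
over $\cA$. In Step~1, we contract each of its fibers. This is done in
the remote past, where the contraction has size $O(1)$; by \eqref{c2}, it
can be corrected so as to become exponentially small at the present time.
In Step~2, we separate two disks in $\fM$ by separating their first $n$
modes. Theorem (T2) then shows that $\fM$ is homeomorphic to $\R^N$. The
ball $\cI$ is cut out of $\fM$ in Step~3.

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
We take $N$ and $D$ from \eqref{dims}, and $h$ from Lemma~\ref{lem:M}.

\medskip\noindent
{\bf Step 1. The fibers of $\psi$ are cell-like.}
By Proposition~\ref{prop:psi}, we only need to consider $K=\psi^{-1}(a)$
with $a\in\cA$. Let $a(\cdot)$ be the solution on $\cA$ with $a(0)=a$.
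Since $\psi$ is proper, $K$ is compact and the sets
\[
U_\varepsilon=\{p\in P_NH:\|\psi(p)-a\|<\varepsilon\}
\]
form a basis of neighborhoods of $K$. We fix $\varepsilon>0$ and contract
$K$ in $U_\varepsilon$.

Choose $T$ with $24\rho e^{-\alpha T}<\varepsilon/3$. For $T'\ge1$ and
$p\in K$, write $q=\eta_{T+T'}(p)$. By Proposition~\ref{prop:psi},
\[
\|q\|<3\rho,\qquad
\|S(T)S(T')q-S(T)a(-T)\|\le\varepsilon_{T+T'} .
\]
The points $S(T')q$ and $a(-T)$ belong to the compact set
$\overline{S(1)B_{3\rho}}$. On this set $S(T)$ is continuous and
injective, and so it has a uniformly continuous inverse. We can therefore
fix $T'$ so large that
\begin{equation}\label{Tprime}
\varepsilon_{T+T'}<\frac\varepsilon3,\qquad
e^{LT}\sup_{p\in K}\|S(T')q-a(-T)\|<\frac\varepsilon3 .
\end{equation}

Let $\Theta$ be given by Lemma~\ref{lem:corr} for these values of $T$ and
$T'$, with $\gamma=1$. For $s\in[0,1]$ and $p\in K$, set
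\[
x_s=(1-s)S(T')q+s\,a(-T),\qquad
\Phi_s(p)=\eta_{T+T'}^{-1}\Bigl(\Theta\bigl((1-s)q,\,x_s\bigr)\Bigr).
\]
This homotopy is continuous. We have $\Phi_0(p)=p$, and $\Phi_1$ is
constant. Both $x_s$ and $S(T')((1-s)q)$ lie in $B_{3\rho}$, so \eqref{c2}
gives
\[
\|\psi_{T+T'}(\Phi_s(p))-S(T)x_s\|\le24\rho e^{-\alpha T}
<\frac\varepsilon3 .
\]
By \eqref{Tprime} and (P3), $\|S(T)x_s-a\|<\varepsilon/3$. Together with
\eqref{PB}, these bounds show that $\Phi_s(p)\in U_\varepsilon$.

\medskip\noindent
{\bf Step 2. The set $\fM$ has the disjoint disks property.}
Let $g_1,g_2:\mathbb D\to\fM$ be continuous, and let $\varepsilon>0$. By
Step~1 and (T1), there are continuous maps
$\tilde g_i:\mathbb D\to P_NH$ with
$\|\psi\circ\tilde g_i-g_i\|<\varepsilon$ on $\mathbb D$. Since $n\ge5$,
general position provides continuous maps $c_i:\mathbb D\to P_nH$, with
disjoint images, such that $\|c_i-P_n\psi\circ\tilde g_i\|<\varepsilon$.
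Let $\delta\in(0,\varepsilon)$ be a lower bound for the distance between
these two images.

Choose $T'\ge1$ with $\varepsilon_{T'}<\delta/4$. Let $\Theta$ be given by
Lemma~\ref{lem:corr} with this $T'$, with $T=0$, and with
$\gamma=\delta/(8\varepsilon)$. Define the following maps on $\mathbb D$:
\begin{gather*}
v_i=\psi_{T'}\circ\tilde g_i,\qquad x_i=c_i+Q_nv_i,\\
\hat p_i=\Theta(\eta_{T'}\circ\tilde g_i,\,x_i),\qquad
\hat g_i=\psi\circ\eta_{T'}^{-1}\circ\hat p_i .
\end{gather*}
The maps $\hat g_i$ are continuous and take values in $\fM$. We have
$\|x_i-v_i\|\le2\varepsilon$, and by \eqref{PB},
$\|\hat g_i-S(T')\hat p_i\|<\delta/4$. Now \eqref{c1} gives
\[
\|\hat g_i-g_i\|\le\tfrac\delta4+6\varepsilon+\tfrac\delta4+\varepsilon
<8\varepsilon ,
\]
and \eqref{c3} gives
\[
\|P_n\hat g_i-c_i\|<\tfrac\delta4+2\varepsilon\gamma=\tfrac\delta2 .
\]
Hence $\hat g_1$ and $\hat g_2$ have disjoint images.

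\medskip\noindent
{\bf Step 3. Construction of $\cI$.}
By Lemma~\ref{lem:M}(iii), $\fM$ embeds in $\R^D$, so it is
finite-dimensional. By Steps 1 and 2 and (T2), $\fM$ is homeomorphic to
$\R^N$.

Outside $B_{2\rho}$, the set $\fM$ coincides with $P_NH$. Thus the sphere
$\Sigma=\{p\in P_NH:\|p\|=3\rho\}$ is bicollared in $\fM$. The part of
$\fM$ outside $B_{3\rho}$ is connected and not precompact, and
$\fM\cap B_{3\rho}$ is compact. By (T3), $\fM\cap B_{3\rho}$ is a closed
$N$-ball with boundary $\Sigma$. By (P2), we can fix $t_*$ with
$S(t_*)B_{3\rho}\subset\cB$. We define
\[
\cI:=S(t_*)(\fM\cap B_{3\rho}).
\]
Since $S(t_*)$ is continuous and injective, $\cI$ is a closed $N$-ball.
Since $S(t_*)\cA=\cA\subset\fM\cap B_\rho$, the interior of $\cI$ contains
$\cA$.

By invariance of domain, $\mathring\cI$ is open in $\fM$, and each $S(t)$
restricts to an open embedding of $P_NH\setminus B_{2\rho}$ into $\fM$.
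These embeddings are $C^1$ immersions, by (P4) and
Proposition~\ref{prop:mono}. Their images cover $\fM\setminus\cA$ by
Lemma~\ref{lem:M}(ii). This proves (i).

\medskip\noindent
{\bf Step 4. Dynamical properties.}
Both $\fM$ and $B_{3\rho}$ are positively invariant under $S(t)$, and so
is $\cI$. Since $\cI\subset\cB$, where \eqref{PE} and \eqref{RD} coincide,
(ii) follows.

Let $u$ be as in (iii). By \eqref{maxp}, $u(t_1)\in\cB\subset B_\rho$ for
a time $t_1$ that depends only on $\|u(0)\|_\infty$. Apply
Proposition~\ref{prop:track} with $x=u(t_1)$. By (P1), the orbit of the
resulting point of $\fM\cap B_{7\rho}$ enters $B_{3\rho}$ within a fixed
time $t_2$. From time $t_2+t_*$ on, it lies in $\cI$. This gives (iii),
with $t_0=t_1+t_2+t_*$.

Finally, $\cI\subset\fM$ lies in the graph of $h$, and $f=\tilde f$ on
$\cB$. Applying $P_D$ to \eqref{RD} shows that the solutions on $\cI$
project onto solutions of \eqref{IF}. The converse follows from uniqueness
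for \eqref{IF}. This proves (iv).
\end{proof}

\appendix

\section{Proof of Inequality \eqref{LS}}\label{app}

The argument is the standard Lyapunov--Schmidt reduction
\cite{Sim,Chill}. We include it because no regularity of $\Omega$ and no
restriction on $d$ are assumed in the Dirichlet case. We write $f(u)$ for
$f(\cdot,u)$. Fix $k\ge1$ with $\lambda_{k+1}\ge2L$, and set $P=P_k$ and
$Q=Q_k$.

\medskip\noindent
{\bf Step 1. Reduction near a stationary state.}
Let $e\in\cB$ be stationary, so that $\|e\|_\infty\le R_0<R$. By
\eqref{ultra}, the eigenfunctions of $A$ are bounded. Hence $Q$ is bounded
on $L^r$ for $2\le r\le\infty$. By \eqref{ultra} and interpolation,
$A^{-1}=\int_0^\infty e^{-tA}\,\dd t$ maps $L^r$ into $L^{r'}$ whenever
$2\le r\le r'\le\infty$ and $1/r-1/r'<2/d$.

The operator $J=A^{-1}Qf_s(e)$ has norm at most $\frac12$ on $L^2$. It is
bounded on $L^\infty$, and some power $J^j$ maps $L^2$ into $L^\infty$.
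The identity
\[
(I-J)^{-1}=I+J+\dots+J^{j-1}+J^j(I-J)^{-1}
\]
shows that $I-J$ is invertible on $QH\cap L^\infty$. By the implicit
function theorem in this space, the equation $q=A^{-1}Qf(p+q)$ has a
solution $q(p)$ for $p\in PH$ near $p_0=Pe$, with $q(p_0)=Qe$. This
solution is $C^1$ in $p$, and it is analytic under (H3a).

Set $\bar u=p+q(p)$, which belongs to $\cB$ for $p$ near $p_0$, and set
$\Gamma(p)=\cE(\bar u)$. Since $Q\cE'(\bar u)=0$, we have
$\nabla\Gamma(p)=\cE'(\bar u)$. Near $p_0$, for some
$\theta\in(0,\frac12]$,
\begin{equation}\label{fdL}
|\Gamma(p)-\Gamma(p_0)|^{1-\theta}\le C\|\nabla\Gamma(p)\| .
\end{equation}
Under (H3a), $\Gamma$ is analytic, and this is the inequality of
{\L}ojasiewicz \cite{Loj}. Under (H3b), the Hessian of $\Gamma$ at $p_0$
is the injective map $\xi\mapsto(A-f_s(e))(\xi+Dq(p_0)\xi)$, and
\eqref{fdL} holds with $\theta=\frac12$.

\medskip\noindent
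{\bf Step 2. The local inequality.}
Let $u\in\cB\cap D(A)$ be close to $e$ in $H$, with $\|\cE'(u)\|\le1$. Set
$p=Pu$ and $y=u-\bar u\in QH$. Then $\langle\cE'(\bar u),y\rangle=0$, so
\[
\langle\cE'(u),y\rangle\ge\|A^{1/2}y\|^2-L\|y\|^2
\ge\tfrac12\|A^{1/2}y\|^2 .
\]
Hence $\|A^{1/2}y\|\le C\|\cE'(u)\|$. It follows that
\begin{gather*}
|\cE(u)-\Gamma(p)|\le C\|A^{1/2}y\|^2\le C\|\cE'(u)\|^2,\\
\|\nabla\Gamma(p)\|\le\|P\cE'(u)\|+L\|y\|\le C\|\cE'(u)\| .
\end{gather*}
Together with \eqref{fdL}, this gives
$|\cE(u)-\cE(e)|^{1-\theta}\le C\|\cE'(u)\|$.

\medskip\noindent
{\bf Step 3. The global inequality.}
The stationary states in $\cB$ form a closed subset of $H$ that is bounded
in $D(A)$, hence a compact set. Cover it by finitely many of the open
neighborhoods of Step~2. Let $\mathcal C$ be the set of the energies of
their centers, and let $\theta$ be the smallest of their exponents.

There is $\varepsilon\in(0,1)$ such that every $u\in\cB\cap D(A)$ with
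$\|\cE'(u)\|\le\varepsilon$ lies in one of these neighborhoods. Otherwise
there would be a sequence $u_j$ outside all of them with
$\cE'(u_j)\to0$. It would be bounded in $D(A)$, and a subsequence would
converge in $H$ to a stationary state, a contradiction. So \eqref{LS}
holds when $\|\cE'(u)\|\le\varepsilon$. It holds also when
$\|\cE'(u)\|>\varepsilon$, because its left-hand side is bounded. \qed

\end{document}
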